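\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\pvd}{pvd}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\MF}{MF}
\newcommand{\Dsg}{\mathcal{D}_{\mathrm{sg}}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\cale}{\mathcal{E}}
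\newcommand{\calt}{\mathcal{T}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\dq}{/^{\mathbb L}}

\title{Realizing singularity categories by syzygies over finite-dimensional algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the complete isolated hypersurface singularities in characteristic zero whose dg singularity category is that of a finite-dimensional algebra. They are the ADE singularities of even dimension and the nodes of odd dimension, and the algebra can be chosen to be Gorenstein. Among complete normal complex surface singularities, the ones that occur are exactly the rational ones. The cluster category of a Jacobi-finite quiver with potential occurs if and only if the potential is rigid.

The existence statements rest on a converse to the theorem of Lenzing that underlies the no loop conjecture. In its simplest form, it says that a finite-dimensional algebra is a quotient of a finite-dimensional algebra of finite global dimension if and only if every element of its radical is a sum of commutators.
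\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsubsection*{Overview}
The singularity category $\Dsg(\Lambda)$ of a noetherian ring is obtained from its stable module category by inverting the syzygy functor. If $\Lambda$ is Gorenstein, it is the stable category of Cohen-Macaulay modules \cite{Bu}. This paper is about the problem of deciding which of the triangulated categories met in geometry and in cluster theory are singularity categories of \emph{finite-dimensional} algebras.

For singularities, the first example is Kn\"orrer's equivalence between the surface singularity of type $A_n$ and $k[x]/(x^{n+1})$, see \cite{Kn}. Kalck and Karmazyn extended it to cyclic quotient surface singularities \cite{KK}. The problem is also the local part of the question of which singular projective varieties have a tilting object \cite{KKS,KPS,KKP}. Kalck, Klapproth and Pavic excluded many hypersurface singularities of odd dimension \cite{KKP}. To our knowledge, the problem has remained open for general hypersurfaces, and even for the Kleinian singularities of types $D$ and $E$.

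In cluster theory, the work of Schiffler and Serhiyenko \cite{SS} realizes the 2-cluster category of type $\mathbb A$ by syzygies over dimer tree algebras. In their model, seen from inside its singularity category, the algebra is a finite configuration of objects, namely the radicals of the indecomposable projectives. This configuration controls every other object, and in particular its nilpotent endomorphisms.

Our problem goes in the opposite direction. We start from a triangulated category and ask whether it contains a configuration of radicals. Such a configuration filters each object so that a given nilpotent endomorphism becomes strictly triangular. Hence nilpotent endomorphisms must have trace zero. We show that, for a large class of categories, nothing else is required.

\subsubsection*{Main results}
Let $k$ be an algebraically closed field of characteristic zero. All equivalences are equivalences of dg categories. Call a finite-dimensional algebra $B$ \emph{trace-free} if $\rad B$ lies in the linear span $[B,B]$ of the commutators. Lenzing proved that algebras of finite global dimension are trace-free \cite{Le}. In particular, their quivers have no loops \cite{Ig}.

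Let $R$ be a smooth dg algebra such that $H^iR=0$ for $i>0$ and $H^0R$ is finite-dimensional. Let
\[\calc(R)=\per R/\pvd R\]
be the quotient of the perfect modules by the modules with finite-dimensional cohomology. Generalized cluster categories have this form \cite{Am}. So do the singularity categories of complete isolated singularities with a noncommutative resolution \cite{KY}.

\begin{thm}[Theorem \ref{main}]\label{intro main}
The following are equivalent.
\begin{itemize}
\item[(a)] $H^0R$ is trace-free.
\item[(b)] $R$ is the derived quotient $\Gamma\dq\Gamma e\Gamma$ of a finite-dimensional algebra $\Gamma$ of finite global dimension by an idempotent $e$.
\item[(c)] $\calc(R)\simeq\Dsg(\Lambda)$ for a finite-dimensional algebra $\Lambda$.
\end{itemize}
If $R$ is the derived tensor algebra of a two-sided tilting complex over a finite-dimensional algebra of finite global dimension, then $\Lambda$ in \textup{(c)} can be chosen to be Gorenstein.
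\end{thm}

Together with a second trace computation, this solves the problem for hypersurfaces.

\begin{thm}[Theorem \ref{hyp}]\label{intro hyp}
Let $\calo=k[[x_0,\ldots,x_d]]/(f)$ be an isolated singularity. Then $\Dsg(\calo)\simeq\Dsg(\Lambda)$ for some finite-dimensional algebra $\Lambda$ if and only if
\begin{itemize}
\item $d$ is even and $f$ is of type ADE, or
\item $d$ is odd and $f$ is of type $A_1$.
\end{itemize}
In both cases $\Lambda$ can be chosen to be Gorenstein.
\end{thm}

\subsubsection*{A small example}
For the Kleinian singularity $D_4$, the algebra $H^0R$ is the preprojective algebra of type $D_4$. Its corner at the central vertex is the exterior algebra on two generators $x,y$. The socle element $c=xy$ is a commutator only because $xy=-yx$.

Write $\sim$ for the equivalence relation on square matrices generated by $aw\sim wa$. Then $c\sim -c$. Since $c^2=0$, we also have
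\[\begin{pmatrix}c&1\\0&\pm c\end{pmatrix}=\begin{pmatrix}1\\ \pm c\end{pmatrix}\begin{pmatrix}c&1\end{pmatrix}\sim c\pm c.\]
A nilpotent triangular matrix is equivalent to its diagonal part, so $2c\sim c\oplus c\sim c\oplus(-c)\sim0$. A chain of such steps from $2c$ to $0$ is a representation of the Auslander algebra of some $k[t]/(t^n)$. Our algebra $\Gamma$ is assembled from these Auslander algebras, one for each element of a basis of the radical.

\subsubsection*{Applications}
The first application is the converse of Lenzing's theorem.

\begin{corollary}[Corollary \ref{cor quot}]
A finite-dimensional algebra is a quotient of a finite-dimensional algebra of finite global dimension if and only if it is trace-free.
\end{corollary}

The next one extends the theorem of Kalck and Karmazyn, and the extension is optimal for normal surfaces.

\begin{corollary}[Corollaries \ref{cor G} and \ref{cor surf}]
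The singularity category of a complete normal surface singularity over $\mathbb C$ is that of a finite-dimensional algebra if and only if the singularity is rational. Every complete isolated quotient singularity has this property as well.
\end{corollary}

\begin{corollary}[Corollary \ref{cor cluster}]
The cluster category of a Jacobi-finite quiver with potential $(Q,W)$ is the singularity category of a finite-dimensional algebra if and only if $W$ is rigid.
\end{corollary}

\begin{corollary}[Corollary \ref{cor tilt}]
Let $X$ be a projective variety with isolated singularities and a tilting object. Every hypersurface singularity of $X$ is a node if $\dim X$ is odd, and is of type ADE if $\dim X$ is even.
\end{corollary}

\subsubsection*{A few words about the proof}
The main difficulty is to find a smooth, proper and connective dg algebra with a map to $R$ that is surjective on $H^0$. The Auslander algebras above reach one element at a time. Our main tool, Lemma \ref{sum}, merges two partial solutions whenever the sum of their images is a subalgebra. Afterwards we impose the relations of $R$ one by one, and we remove the cohomology in negative degrees. In both steps we adjoin a new projective with a prescribed radical. The Gorenstein property is obtained by replacing a gluing bimodule with a perfect approximation.

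\subsubsection*{Related work}
The algebras in \cite{KK} are corners of quasi-hereditary algebras. Example \ref{ex qh} shows why that approach does not reach $D_4$. Obstructions from negative $K$-theory appear in \cite{KKS,KPS}. The obstructions in \cite{KKP} come from loops and 2-cycles in the quivers of cluster-tilting objects, and they include the odd-dimensional ADE case of Corollary \ref{cor tilt}. They apply to triangle equivalences, whereas ours use dg equivalences. Our trace condition can be phrased in terms of Bass's $NK$-groups, whose relation to singularities is studied in \cite{CHWW,Sh}.

Many cluster categories are known to be stable categories of Cohen-Macaulay modules over finite-dimensional Gorenstein algebras \cite{BIRS,ART,SS}. Graded Gorenstein trivial extensions are studied in \cite{MY}. Among our tools, the link between the relation $\sim$ and $K$-theory is due to Boyle and Schmieding \cite{BS}. The gluing constructions are in the spirit of Orlov \cite{Or2} and Efimov \cite{Ef}, and universal extensions were used to produce tilting objects by Hille and Perling \cite{HP}.

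\subsubsection*{Future directions}
Our algebras are very large, and it would be good to have a small one for $D_4$. We do not know whether a projective variety with a tilting object can have a singularity of type $D$ or $E$. Nor do we know whether $\Lambda$ can be chosen Gorenstein for every rigid Jacobi-finite potential.

\section{Preliminaries}\label{sect 2}
Modules are right modules, $D=\Hom_k(-,k)$, and tensor products are derived. Triangulated categories, functors and quotients are understood at the dg level. We abbreviate $\calr/\thick F$ to $\calr/F$.

A dg algebra $R$ is \emph{connective} if $H^iR=0$ for $i>0$, \emph{proper} if $\dim H^*R<\infty$, and \emph{smooth} if it is perfect as a bimodule. A proper $R$ is \emph{Gorenstein} if $\thick R=\thick DR$. The last three properties depend only on $\per R$, and we also apply them to this category.

Suppose $R$ is connective and $\dim H^0R<\infty$, and put $\ell=H^0R/\rad H^0R$. Then $R$ is smooth if and only if $\ell\in\per R$, and in that case every $H^iR$ is finite-dimensional. Indeed, if $\ell$ is perfect, this finiteness is proved in \cite[Section 2]{KY}, and the cells of the minimal bimodule resolution of $R$ are counted by $\ell\otimes_R\ell$.

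Being trace-free means that $\dim B/[B,B]$ is the number of simple $B$-modules. This property is Morita invariant and passes to quotients.

\subsection{Gluing}\label{sect glue}
Let $X$ be a dg $\Gamma_2$-$\Gamma_1$-bimodule. The \emph{gluing} along $X$ is the perfect derived category of
\[\begin{pmatrix}\Gamma_2&X\\0&\Gamma_1\end{pmatrix}.\]
It is generated by objects $U_1,U_2$ with $\REnd U_i=\Gamma_i$, $\RHom(U_1,U_2)=X$ and $\RHom(U_2,U_1)=0$. A functor out of the gluing amounts to functors $\Phi_i$ out of $\per\Gamma_i$, together with a bimodule map $X\to\RHom(\Phi_1U_1,\Phi_2U_2)$.

If $\Gamma_1,\Gamma_2$ are smooth and proper and $\dim H^*X<\infty$, then the gluing is smooth and proper \cite{LS,Or2}. If $\Gamma_1,\Gamma_2$ are Gorenstein and $X$ is perfect on each side, then the gluing is Gorenstein. For in that case a module is perfect exactly when both of its components are, and the dual statement holds for the thick subcategory generated by the injectives.

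\subsection{Silting objects}
An object $U\in\calr$ is \emph{silting} if $\thick U=\calr$ and $\REnd U$ is connective. We need two standard facts. In both of them, $\calr$ is proper and $U$ is silting.

\begin{lemma}[Bongartz completion, {\cite[Section 2]{Ai}}]\label{bongartz}
Let $C$ be the cone of a morphism in $\add U$, and suppose $\Hom(C,C[1])=0$. For $W\in\add U$, choose a triangle $W\to\widetilde W\to C_W\to W[1]$ whose last map is a right $\add C$-approximation. Then $C\oplus\widetilde U$ is silting.
\end{lemma}

\begin{lemma}[Silting reduction, {\cite[Section 3]{IY}}]\label{reduction}
Let $F\in\add U$. Then $U$ is silting in $\calr/F$, and its endomorphism algebra there is $\End U$ modulo the maps factoring through $\add F$. If $\Hom(X,F[i])=0=\Hom(F,Y[i])$ for all $i>0$, then $\Hom_\calr(X,Y)\to\Hom_{\calr/F}(X,Y)$ is onto.
\end{lemma}

For an idempotent $e$ of $\Gamma$, the \emph{derived quotient} $\Gamma\dq\Gamma e\Gamma$ is the dg endomorphism algebra of $\Gamma$ in $\per\Gamma/e\Gamma$. If $\Gamma$ is an ordinary algebra, it is connective with $H^0=\Gamma/\Gamma e\Gamma$. It is smooth whenever $\Gamma$ is.

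\subsection{Singularity categories}
For a proper dg algebra or category $\calk$, put $\Dsg(\calk)=\pvd\calk/\per\calk$. For a finite-dimensional algebra this is the usual singularity category, and it is idempotent complete \cite{Ch}.

\begin{lemma}\label{invariance}
Let $\calk$ be proper and let $\cale\subset\calk$ be a smooth and proper thick subcategory. Then $\Dsg(\calk)\simeq\Dsg(\calk/\cale)$.
\end{lemma}
\begin{proof}
Every $M\in\pvd\calk$ restricts to a perfect $\cale$-module. Hence there is a triangle $M'\to M\to M''$ with $M'\in\cale$ and $M''\in\cale^\perp$. Thus $(\pvd\calk)/\cale\simeq\cale^\perp=\pvd(\calk/\cale)$, and under this equivalence the image of $\calk$ generates the perfect modules.
\end{proof}

\begin{prop}[\cite{KY}]\label{KY}
Let $\Gamma$ be an algebra of finite global dimension that is module-finite over a complete local noetherian $k$-algebra with residue field $k$. Let $e$ be an idempotent with $\dim\Gamma/\Gamma e\Gamma<\infty$. Then $R=\Gamma\dq\Gamma e\Gamma$ is smooth, and $\Dsg(e\Gamma e)\simeq\calc(R)$.
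\end{prop}

Both sides are the quotient of $\mathcal D^b(\Gamma)$ by $e\Gamma$ and the simple $\Gamma/\Gamma e\Gamma$-modules, so the equivalence holds at the dg level.

\subsection{Traces}\label{sect trace}
A morphism $\phi\colon X\to X[i]$ in a dg category $\calt$ has a class $\tr\phi\in HH_{-i}(\calt)$ in Hochschild homology. These classes are compatible with functors, and they are additive along finite degreewise split filtrations preserved by $\phi$. Hochschild homology is additive on triangles of functors, and it takes quotient sequences to long exact sequences \cite{Ke1}.

Let $K\supset k$ be an algebraically closed field with a $k$-derivation $\partial$. Make $K[\varepsilon]/(\varepsilon^2)$ into a $K$-bimodule by twisting one of the two actions with $\lambda\mapsto\lambda+\varepsilon\,\partial\lambda$. Tensoring with it gives each dg module $X$ over $\calt\otimes K$ a self-extension
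\[\kappa_X\colon X\to X[1],\]
called its \emph{Kodaira--Spencer class}. This class is preserved by functors defined over $k$. For a module given by matrices $\rho(a)$, it is the class of the cocycle $a\mapsto\partial\rho(a)$. For a matrix factorization with differential $\delta$, it is the class of $\pm\partial\delta$.

\section{Radicals and nilpotent endomorphisms}\label{sect 3}
In this section we first derive the restrictions that a configuration of radicals imposes on a category. Then we show how to simplify a nilpotent endomorphism over a trace-free algebra.

\subsection{The trace obstruction}
Over a finite-dimensional algebra $\Lambda$, each simple module $S(i)$ is isomorphic to $(\rad P(i))[1]$ in $\Dsg(\Lambda)$. So a composition series is a filtration by shifted radicals.

\begin{prop}\label{obstruction}
Let $\Lambda$ be a finite-dimensional algebra.
\begin{itemize}
\item[(a)] Every nilpotent endomorphism $\phi$ in $\Dsg(\Lambda)$ satisfies $\tr\phi=0$.
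\item[(b)] Every endomorphism $\phi$ of an object $X\in\Dsg(\Lambda\otimes K)$ satisfies $\tr(\kappa_X\phi)=0$.
\end{itemize}
\end{prop}
\begin{proof}
Let $M$ be a module with a finite filtration by submodules. Suppose that $\xi\in\Ext^i(M,M)$ is represented by a Hochschild cocycle whose values strictly lower the filtration. Then $\xi$ acts on the bar resolution of $M$ by a map that strictly lowers the induced filtration, so $\tr\xi=0$.

Morphisms between modules in the singularity category are given by $\varinjlim\underline{\Hom}(\Omega^nM,\Omega^nN)$, and every object is a shift of a module. So in both parts we may assume that $\phi$ is an endomorphism of a module $M$.

(a) By Fitting's lemma, $M=M'\oplus M''$ with $\phi$ nilpotent on $M'$ and invertible on $M''$. Then $M''=0$ in $\Dsg(\Lambda)$. Now filter $M'$ by the kernels of the powers of $\phi$.

(b) Since $K$ is algebraically closed, $M$ has a composition series that is stable under $\phi$. The simple modules are defined over $k$. Hence there is an adapted basis of $M$ in which the diagonal blocks of all $\rho(a)$, $a\in\Lambda$, have entries in $k$. The cocycle $a\mapsto\partial\rho(a)\,\phi$ then strictly lowers the filtration.
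\end{proof}

\subsection{Strong shift equivalence}
Let $B$ be a basic finite-dimensional algebra. On nilpotent endomorphisms of finitely generated projective $B$-modules, let $\sim$ be the equivalence relation generated by $aw\sim wa$, where $w\colon P\to P'$ and $a\colon P'\to P$. This is \emph{strong shift equivalence}. The following proposition is in essence a special case of the results of \cite{BS}, and we include a proof.

\begin{prop}\label{sse}
If $B$ is trace-free, then every nilpotent endomorphism of a finitely generated projective module is equivalent to the endomorphism of the zero module.
\end{prop}
\begin{proof}
The equivalence classes form a commutative monoid under $\oplus$, in which zero endomorphisms are trivial. We have
\[\begin{pmatrix}c&x\\0&c'\end{pmatrix}=\begin{pmatrix}1&0\\0&c'\end{pmatrix}\begin{pmatrix}c&x\\0&1\end{pmatrix}\sim\begin{pmatrix}c&xc'\\0&c'\end{pmatrix}.\]
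Since $c'$ is nilpotent, iterating this step leads to $c\oplus c'$. So the class is additive on short exact sequences.

If $c^n=0$, then $(P,c)$ is a quotient of $(P[t]/t^n,t)$, which is filtered by zero endomorphisms. The kernel is therefore an inverse of $(P,c)$. Thus the monoid is a group, and it is a quotient of the group $\mathrm{Nil}_0(B)$. By \cite[Chapter XII]{Ba}, we have $\mathrm{Nil}_0(B)\cong\ker(K_1(B[t])\to K_1(B))$.

Write $B=\ell\oplus J$, where $\ell$ is a product of copies of $k$ and $J=\rad B$. The group $K_1(B[t])$ is the direct sum of $K_1(\ell[t])=K_1(\ell)$ and the image of $1+J[t]$. The logarithm identifies the abelianization of $1+J[t]$ with $(J/[J,J])[t]$. Taking coinvariants under conjugation by $\ell^\times$ gives $(J/[B,B])[t]$, which is zero. Hence $K_1(B[t])=K_1(\ell)$ and $\mathrm{Nil}_0(B)=0$.
\end{proof}

\section{Construction and properties of frames}\label{sect 4}
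Throughout this section, $R$ is a connective dg algebra such that $B=H^0R$ is finite-dimensional, basic and trace-free. The homotopy category of $\add R\subset\per R$ is the category of finitely generated projective $B$-modules.

\begin{definition}
Let $P\in\add R$. A \emph{frame} on $P$ consists of
\begin{itemize}
\item a smooth and proper category $\calr$ with a silting object $U$,
\item a functor $\Phi\colon\calr\to\per R$ with $\Phi U\in\add R$, and
\item a direct summand $V$ of $U$ with an isomorphism $\Phi V\cong P$.
\end{itemize}
The \emph{image} of the frame is the subalgebra $\Phi(\End V)\subset\End P$. The frame is \emph{full} if $V=U$.
\end{definition}

Changing the isomorphism $\Phi V\cong P$ replaces the image by a conjugate. Our goal is a full frame on $R$ with image $B$.

\subsection{Elementary frames}

\begin{lemma}\label{elementary}
For each $c\in\rad B$ there is a frame on $R$ whose image is the subalgebra $k[c]$ generated by $c$.
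\end{lemma}
\begin{proof}
Proposition \ref{sse} gives objects $0=P_0,P_1,\ldots,P_n=R$ of $\add R$ and maps $a_j\colon P_{j-1}\to P_j$ and $w_j\colon P_j\to P_{j-1}$ such that
\[a_nw_n=c\qquad\text{and}\qquad a_jw_j=w_{j+1}a_{j+1}\quad\text{for }1\le j<n.\]
The second set of equations defines the Auslander algebra $\Gamma$ of $k[t]/(t^n)$. It has global dimension at most two, so it has a cofibrant model generated by the arrows in degree $0$ and the relations in degree $-1$. Choosing cocycles for the arrows and null-homotopies for the relations defines a functor $\per\Gamma\to\per R$. Take $U=\Gamma$, and let $V$ be the projective at the vertex $n$. Its endomorphism algebra is generated by $a_nw_n$.
\end{proof}

\subsection{Sums of frames}

\begin{lemma}\label{sum}
Suppose that two frames on $P$ have images $B_1$ and $B_2$, and that the subspace $B_1+B_2$ is a subalgebra of $\End P$. Then there is a frame on $P$ whose image contains $B_1+B_2$. It is full if both given frames are full.
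\end{lemma}
\begin{proof}
Write the silting objects of the two frames as $U_i=V_i\oplus V_i'$, and let $\Gamma_i=\REnd U_i$. The bimodule $M=\RHom(\Phi_1U_1,\Phi_2U_2)$ is connective. Let $t\in H^0M$ be the identity of the common summand $P$, extended by zero. Let $\overline X\subset H^0M$ be the subbimodule generated by $t$.

Choose a connective bimodule $X$ with finite-dimensional cohomology and a map $X\to M$ that identifies $H^0X$ with $\overline X$. For instance, one can lift a finite free presentation of $\overline X$. Let $\calr$ be the gluing along $X$. It is smooth and proper, $U_1\oplus U_2$ is silting, and $\Phi_1,\Phi_2$ extend to a functor $\Phi$ on $\calr$.

The functor $\Phi$ maps $\Hom(V_1,V_2)$ bijectively onto $B_2B_1=B_1+B_2$. Therefore
\[\Hom(V_1,V_2)=t\End V_1+(\End V_2)\,t.\]
This says precisely that the cone $C$ of $t\colon V_1\to V_2$ satisfies $\Hom(C,C[1])=0$. Note that $\Phi C=0$. In the notation of Lemma \ref{bongartz}, put
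\[V=C\oplus\widetilde V_2,\qquad U=V\oplus\widetilde{V_1'}\oplus\widetilde{V_2'}.\]
The omitted summand $\widetilde V_1$ lies in $\thick V$, so $U$ is silting. Moreover $\Phi V\cong P$ and $\Phi U\in\add R$.

Let $\iota\colon V_2\to\widetilde V_2$ be the canonical map and let $g\in\Hom(V_1,V_2)$. Since $\Hom(C,\widetilde V_2[1])=0$, there is $h\in\End\widetilde V_2$ with $h\iota t=\iota g$. Then $\Phi h=\Phi g$ in $\End P$. So the image of the new frame contains $B_1+B_2$.
\end{proof}

\subsection{Existence of a surjective full frame}

\begin{prop}\label{full}
There is a full frame on $R$ with image $B$.
\end{prop}
\begin{proof}
(1) We first construct a frame with image $B$ that need not be full. Write $B=\ell\oplus\rad B$, and choose ideals $0=I_0\subset I_1\subset\dots\subset I_s=\rad B$ with $\dim I_j=j$. The functor $\per\ell\to\per R$ gives a frame with image $\ell$.

Suppose that some frame has an image $B'\supset\ell+I_j$, and choose $c\in I_{j+1}\setminus I_j$. Then $B'+k[c]=B'+I_{j+1}$ is a subalgebra. By Lemmas \ref{elementary} and \ref{sum}, some frame has an image containing $\ell+I_{j+1}$. After $s$ steps the image is $B$.

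(2) In the resulting silting object $V\oplus V'$, replace $V$ by $V^n$. Choose $n$ so large that $Q=\Phi V'$ admits a split monomorphism $m\colon Q\to P$, where $P=R^n$. We obtain a full frame on $W=P\oplus Q$. Let $E=\End W$, and let $p\in E$ be the projection onto $P$. The image $G$ of this frame contains $pEp$.

View $m$ as an element of $pE(1-p)$, so that $m^2=0$. As $m$ is split, $pE(1-p)=pEp\,m$. Hence
\[G^+=G+Gm=G+GpE.\]
This is a subalgebra, because $GpE$ is a right ideal of $E$ and a left $G$-module. It contains $m$, and therefore it contains the conjugate $G'=(1+m)G(1-m)$.

On the other hand, $mGp\subset pEp\subset Gp$, so $(1+m)Gp=Gp$. It follows that $G'\supset Gp(1-m)$, and thus $G+G'\supset Gm$. We conclude that $G+G'=G^+$. By Lemma \ref{sum}, there is a full frame on $W$ whose image $G''$ contains $pE=\Hom(W,P)$.

(3) Let $h$ be the automorphism of $W$ that interchanges the summands $Q$ and $m(Q)$. Then $pE+hpE=E$, so $G''+hG''h^{-1}=E$. Lemma \ref{sum} gives a full frame on $W$ with image $E$.

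For this frame, $\End U\to\End W$ is onto. So each indecomposable summand of $U$ is sent to zero or to an indecomposable object. Non-isomorphic summands with nonzero images have non-isomorphic images. After adjusting multiplicities in $U$, we have $\Phi U\cong R$.
\end{proof}

\section{Construction of the algebra}\label{sect 5}

\begin{definition}
A \emph{realization} of a connective dg algebra $R$ consists of a smooth and proper category $\calr$, a silting object $U$, a direct summand $F$ of $U$, and an equivalence $\calr/F\simeq\per R$ that sends $U$ to $R$.
\end{definition}

A dg algebra with a realization is smooth, and its cohomology is finite-dimensional in each degree. In this section we turn the frame of Proposition \ref{full} into a realization, and then into an ordinary algebra.

\subsection{Imposing relations}

\begin{lemma}\label{cell}
Suppose $R$ has a realization. Let $P_a,P_b$ be indecomposable summands of $R$, and let $c\colon P_a\to P_b$ be a cocycle of degree $-j\le0$. Let $R\langle y\rangle$ be obtained by freely adjoining $y\colon P_a\to P_b$ with $dy=c$. Then $R\langle y\rangle$ has a realization.
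\end{lemma}
\begin{proof}
Let $U_a,U_b$ be summands of $U$ that map to $P_a,P_b$. Put $Y_0=U_b[-j]$. For $0\le i<j$, let $Y_{i+1}$ be the cone of a right $\add F[i-j]$-approximation of $Y_i$. By induction, $\Hom(F,Y_i[s])=0$ for $s>j-i$. The object $Y=Y_j$ is an iterated extension of objects of $\add U[-s]$ with $0\le s\le j$. Hence
\[\Hom(F,Y[s])=0=\Hom(Y,U[s])\qquad\text{for }s>0.\]
Moreover $Y\cong P_b[-j]$ in $\calr/F$. By Lemma \ref{reduction}, $c$ lifts to a map $\tilde c\colon U_a\to Y$. Complete it to a triangle $Z\to U_a\to Y$.

Let $\calr'$ be the gluing of $\calr$ and $\per k=\thick N$ in which $\RHom(N,U)=\RHom(Z,U)$. There is a tautological map $N\to Z$. Let $C$ be the cone of the composite $N\to Z\to U_a$. Then
\[\RHom(U,C)\cong\RHom(U,U_a),\qquad \RHom(C,U)\cong\RHom(Y,U),\qquad \RHom(C,N[1])\cong k.\]
Thus $\REnd C$ is an extension of $k$ by $\RHom(Y,U_a)$. All these complexes are connective, so $U\oplus C$ is silting in $\calr'$.

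By Section \ref{sect glue}, a functor out of $\calr'$ consists of a functor $\Psi$ out of $\calr$, an object $N'$ and a map $N'\to\Psi Z$. It annihilates $C$ exactly when $N'\to\Psi U_a$ is invertible. The space of such pairs $(N',N'\to\Psi Z)$ is the space of sections of $\Psi Z\to\Psi U_a$, that is, the space of null-homotopies of $\Psi\tilde c$. Therefore $\calr'/(F\oplus C)$ has the universal property of $\per R\langle y\rangle$.
\end{proof}

\begin{prop}\label{realization}
Let $R$ be smooth and connective, with $H^0R$ finite-dimensional and trace-free. Then $R$ has a realization.
\end{prop}
\begin{proof}
We may assume that $H^0R$ is basic. Take the frame of Proposition \ref{full}, and let $F$ be the sum of the indecomposable summands of $U$ that $\Phi$ annihilates. Let $R_0$ be the dg endomorphism algebra of $U$ in $\calr/F$. Then $R_0$ has a realization. The functor $\Phi$ induces a map $R_0\to R$ that is onto on $H^0$ and bijective on the semisimple quotients $\ell$.

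Suppose we have a map $R_j\to R$ such that $R_j$ has a realization and the fibre $I_j$ has no cohomology in degrees above $-j$. Put
\[V_j=H^{-j}I_j\big/\big(\rad H^0R_j\cdot H^{-j}I_j+H^{-j}I_j\cdot\rad H^0R_j\big).\]
Lift a basis of $V_j$ to cocycles of $I_j$, that is, to cocycles of $R_j$ with chosen null-homotopies in $R$. Adjoin generators of degree $-j-1$ that kill them. This gives a map $R_{j+1}\to R$, and $R_{j+1}$ has a realization by Lemma \ref{cell}. By Nakayama's lemma the chosen cocycles generate the bimodule $H^{-j}I_j$. So $I_{j+1}$ has no cohomology in degrees above $-j-1$.

It remains to show that $V_j=0$ for large $j$, because then $R_j\to R$ is eventually a quasi-isomorphism. Let $T_j$ be the cone of $\ell\otimes_{R_j}\ell\to\ell\otimes_R\ell$. It has finite-dimensional cohomology, as both algebras are smooth. The bar construction shows that $H^iT_j=0$ for $i>-j-2$ and that $H^{-j-2}T_j=V_j$. The new generators give a triangle
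\[V_j[j+2]\to T_j\to T_{j+1}\]
whose first map induces this identification. Hence $\dim H^*T_{j+1}=\dim H^*T_j-\dim V_j$, and the claim follows.
\end{proof}

\subsection{Removing the negative degrees}

\begin{lemma}\label{amplitude}
Let $\calr$ be proper with a silting object $U$. Suppose that $n\ge1$ and $\Hom(U,U[i])=0$ for $i<-n$. Let $\calr'$ be the gluing of $\calr$ and $\per k=\thick N$ in which $\RHom(U,N)=\REnd U$. For $W\in\add U$, let $W^+$ be the cone of the canonical map
\[W\to D\Hom(W,N)\otimes N.\]
Then $U'=U^+\oplus N$ is silting in $\calr'$, and $\Hom(U',U'[i])=0$ for $i<-n+1$.
\end{lemma}
\begin{proof}
Clearly $U'$ generates $\calr'$. Let $\Gamma=\REnd U$ and $r=\dim H^0\Gamma$, so that $U^+$ is the cone of $U\to N^r$. We have $\RHom(N,U^+)=k^r$. The complex $\RHom(U^+,N)$ is the fibre of a map $k^r\to\Gamma$ that is bijective on $H^0$. So its cohomology lies in degrees $[-n+1,0]$.

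The map $\RHom(U,U)\to\RHom(U,N^r)=\Gamma^r$ is split injective, since we may include the identity in a basis of $H^0\Gamma$. Hence $\RHom(U,U^+)\cong\Gamma^{r-1}$. Now $\REnd U^+$ is the fibre of
\[k^{r^2}=\RHom(N^r,U^+)\to\RHom(U,U^+).\]
This map is onto on $H^0$, because every map $U\to N^r$ factors through the canonical one. So the cohomology of $\REnd U^+$ also lies in degrees $[-n+1,0]$.
\end{proof}

\begin{corollary}\label{ordinary}
\begin{itemize}
\item[(a)] Let $(\calr,U,F)$ be a realization of $R$. Then $R\simeq\Gamma\dq\Gamma e\Gamma$ for a finite-dimensional algebra $\Gamma$ of finite global dimension, and
\[\Dsg(\thick F)\simeq\Dsg(e\Gamma e)\simeq\calc(R).\]
\item[(b)] Let $\calk$ be Gorenstein with a silting object. Then $\Dsg(\calk)\simeq\Dsg(\Lambda)$ for a finite-dimensional Gorenstein algebra $\Lambda$.
\end{itemize}
\end{corollary}
\begin{proof}
(a) In Lemma \ref{amplitude} we have $\calr'/N\simeq\calr$, and $W^+$ is sent to $W[1]$. So, up to a shift, $(\calr',U',F^+\oplus N)$ is again a realization of $R$. By Lemma \ref{invariance}, the categories $\thick(F^+\oplus N)$ and $\thick F$ have the same singularity category. After finitely many steps, $\Gamma=\REnd U$ is an ordinary algebra. It is smooth, so it has finite global dimension. Let $e$ be the projection onto $F$, and apply Proposition \ref{KY}.

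(b) Apply Lemma \ref{amplitude} repeatedly to $\calk$. Each step preserves the Gorenstein property by Section \ref{sect glue}, and the singularity category by Lemma \ref{invariance}.
\end{proof}

\section{Gorenstein realizations}\label{sect 6}
In this section, $A$ is a finite-dimensional algebra of finite global dimension and $\Theta$ is a two-sided tilting complex of $A$-bimodules. We assume that $R=\bigoplus_{j\ge0}\Theta^{\otimes_Aj}$ is connective, and that $H^0R$ is finite-dimensional and trace-free. Some tensor power of $\Theta$ has no $H^0$. Hence the top cohomological degree of $\Theta^{\otimes j}$ tends to $-\infty$ as $j$ grows.

\subsection{A Gorenstein dg algebra}
Put $R'=M_2(R)$ and
\[H=\begin{pmatrix}A&A\oplus\Theta\\0&A\end{pmatrix}\subset R'.\]
The element $1\in A\subset A\oplus\Theta$ is a map between the two rows of $H$. Let $C_0$ be its cone. A functor out of $\per H$ that annihilates $C_0$ amounts to a functor out of $\per A$ together with a bimodule map from $\Theta$. Therefore $-\otimes_HR'$ induces an equivalence
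\[\per H/C_0\simeq\per R'\simeq\per R.\]

Let $\Lambda_0=\REnd C_0$. It is the fibre of the difference map $A\oplus A\to A\oplus\Theta$. So there is a map of dg algebras $A\to\Lambda_0$ whose cone is the bimodule $\Theta[-1]$. This is analogous to the trivial extensions in \cite{Ke2,Am}. In general $\Lambda_0$ is not connective.

\begin{lemma}\label{approx}
\begin{itemize}
\item[(a)] $\Lambda_0$ is Gorenstein.
\item[(b)] Let $\Gamma$ be smooth and proper, and let $Y$ be a $\Gamma$-$\Lambda_0$-bimodule with finite-dimensional cohomology. Then $Y$ is the homotopy colimit of perfect bimodules $0=Y_{-1}\to Y_0\to Y_1\to\cdots$ with
\[Y_j/Y_{j-1}\cong Y\otimes_A\Theta^{\otimes j}\otimes_A\Lambda_0.\]
The symmetric statement holds for $\Lambda_0$-$\Gamma$-bimodules.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The projection $\Lambda_0\to\Theta[-1]$ induces a $\Lambda_0$-linear map $\Lambda_0\to\RHom_A(\Lambda_0,\Theta[-1])$. On the two layers of $\Lambda_0$ it gives the canonical map $A\to\REnd_A\Theta$ and the identity of $\Theta[-1]$. So it is invertible. We also have $D\Lambda_0=\RHom_A(\Lambda_0,DA)$. Since both $\Theta$ and $DA$ generate $\per A$, we get $\thick\Lambda_0=\thick D\Lambda_0$.

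(b) Filter the reduced bar resolution of $Y$ relative to $A$ by length. The layers are perfect, because $\Gamma^{\mathrm{op}}\otimes A$ is smooth and proper.
\end{proof}

\subsection{Producing a silting object}

\begin{lemma}\label{kernel}
There is a realization $(\calr,U,F)$ of $R$ such that $\thick F$ is the gluing of $\per\Lambda_0$ and $\per\Gamma$ along a $\Lambda_0$-$\Gamma$-bimodule with finite-dimensional cohomology, where $\Gamma$ is smooth and proper.
\end{lemma}
\begin{proof}
Doubling the frame of Proposition \ref{full} gives a map $\Gamma\to R'$ that is onto on $H^0$, with $\Gamma$ smooth, proper and connective.

(1) We claim that there is a connective perfect $\Gamma$-$H$-bimodule $X$ with a map $X\to R'$ that induces isomorphisms $H^0X\cong H^0R'$ and $X\otimes_HR'\cong R'$.

Since $\Gamma$ is smooth, $R'$ is a perfect $\Gamma$-$R'$-bimodule. It is therefore a finite iterated extension of shifts of bimodules $\Gamma e\otimes e'R'$, and the idempotents $e'$ can be chosen in $H$. Up to summands, $\per(\Gamma^{\mathrm{op}}\otimes R')$ is a quotient of $\per(\Gamma^{\mathrm{op}}\otimes H)$, so the essential image of the latter is closed under cones. Hence $R'\cong X'\otimes_HR'$ for a perfect $\Gamma$-$H$-bimodule $X'$.

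The fibre of the localization map $X'\to R'$ is $Y\otimes_{\Lambda_0}C_0$, where $Y=\RHom_H(C_0,X')$. With $Y_m$ as in Lemma \ref{approx}, let $X$ be the cone of $Y_m\otimes_{\Lambda_0}C_0\to X'$. Then $X\otimes_HR'\cong R'$. The fibre of $X\to R'$ has layers $Y\otimes_A\Theta^{\otimes j}\otimes_AC_0$ with $j>m$. For large $m$ these lie in negative degrees, which proves the claim.

(2) Both $H\to R'$ and $\Gamma\to R'$ define full frames on $R^2$, and the second one has image $H^0R'$. Apply the proof of Lemma \ref{sum} with $\Gamma_1=H$, $\Gamma_2=\Gamma$ and the bimodule $X$ from (1). We obtain the gluing $\calr$ along $X$, a functor $\Phi\colon\calr\to\per R$, and a silting object $U$ such that $\End U\to\End\Phi U$ is onto. As before, we may adjust multiplicities so that $\Phi U\cong R$. Let $F$ be the sum of the indecomposable summands of $U$ that $\Phi$ annihilates.

The functor $\calr/F\to\per R$ is induction along a map of connective dg algebras that is onto on $H^0$, with nilpotent kernel there. By Nakayama's lemma, applied to the top cohomology of an object, it has zero kernel. Thus $\ker\Phi=\thick F$.

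(3) Regard $X$ as an object of $\per H\subset\calr$. The cone of the evaluation map $X\to U_2$ generates the subcategory $\cale=(\per H)^\perp\simeq\per\Gamma$. Since $X\otimes_HR'\cong R'$, the functor $\Phi$ annihilates $\cale$. So $\Phi$ is the composite of the quotient functors
\[\calr\to\calr/\cale\simeq\per H\to\per R.\]
It follows that $\calr/F\simeq\per R$. It also follows that $\ker\Phi$ is generated by $C_0$ and $\cale$. Since $\RHom(C_0,\cale)=0$, this kernel is a gluing of the required form.
\end{proof}

\begin{prop}\label{gorenstein}
There is a finite-dimensional Gorenstein algebra $\Lambda$ with $\Dsg(\Lambda)\simeq\calc(R)$.
\end{prop}
\begin{proof}
Take the realization of Lemma \ref{kernel}, and let $Y$ be the gluing bimodule. With $Y_m$ as in Lemma \ref{approx}, put
\[T=\begin{pmatrix}\Lambda_0&Y\\0&\Gamma\end{pmatrix},\qquad T_m=\begin{pmatrix}\Lambda_0&Y_m\\0&\Gamma\end{pmatrix}.\]
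Then $\per T=\thick F$, and each $T_m$ is Gorenstein by Section \ref{sect glue}. Lemma \ref{invariance} and Corollary \ref{ordinary}(a) give
\[\Dsg(T_m)\simeq\Dsg(\Lambda_0)\simeq\Dsg(T)\simeq\calc(R).\]
By Corollary \ref{ordinary}(b), it suffices to find a silting object in $\per T_m$ for some $m$.

The category $\per T$ is the filtered colimit of the categories $\per T_m$. So $F$ is induced from an object $F_{m_0}\in\per T_{m_0}$, and $F_m=F_{m_0}\otimes_{T_{m_0}}T_m$ generates $\per T_m$ for large $m$. The cone of $\REnd F_m\to\REnd F$ is
\[F_{m_0}\otimes_{T_{m_0}}(T/T_m)\otimes_{T_{m_0}}\RHom(F_{m_0},T_{m_0}).\]
The two outer factors are fixed perfect modules, while the top cohomological degree of $T/T_m=Y/Y_m$ tends to $-\infty$. Hence this cone lies in negative degrees for large $m$. Then $\REnd F_m$ is connective, and $F_m$ is silting.
\end{proof}

\section{Main result}\label{sect 7}

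\begin{thm}\label{main}
Let $R$ be a smooth connective dg algebra with $\dim H^0R<\infty$. The following are equivalent.
\begin{itemize}
\item[(a)] $H^0R$ is trace-free.
\item[(b)] $R\simeq\Gamma\dq\Gamma e\Gamma$ for a finite-dimensional algebra $\Gamma$ of finite global dimension and an idempotent $e$.
\item[(c)] $\calc(R)\simeq\Dsg(\Lambda)$ for a finite-dimensional algebra $\Lambda$.
\end{itemize}
If $R$ is the derived tensor algebra of a two-sided tilting complex over a finite-dimensional algebra of finite global dimension, then $\Lambda$ in \textup{(c)} can be chosen to be Gorenstein.
\end{thm}
\begin{proof}
The implication (a)$\Rightarrow$(b) follows from Proposition \ref{realization} and Corollary \ref{ordinary}(a). The implication (b)$\Rightarrow$(c) is Proposition \ref{KY}, and the last statement is Proposition \ref{gorenstein}.

Assume (c), and let $B=H^0R$. Let $e_1,\ldots,e_n$ represent the conjugacy classes of primitive idempotents of $B$. There is an exact sequence
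\[HH_0(\pvd R)\to HH_0(R)=B/[B,B]\to HH_0(\calc(R)).\]
The bimodule $R$ is a finite iterated extension of shifts of the bimodules $Re_i\otimes e_jR$. So the inclusion $\pvd R\to\per R$ is a finite iterated extension of shifts of the functors $M\mapsto Me_i\otimes_ke_jR$. Each of them factors through $\per k$. By additivity, the image of $HH_0(\pvd R)$ lies in the span of the classes of the $e_j$.

Let $c\in\rad B$. By Proposition \ref{obstruction}(a), its class in $HH_0(\calc(R))$ is zero. Hence $c\equiv\sum\lambda_je_j$ modulo $[B,B]$. Taking traces on the simple modules shows that all $\lambda_j$ vanish. Thus $c\in[B,B]$.
\end{proof}

\section{Consequences of the main result}\label{sect 8}

\subsection{Finite global dimension and cluster categories}

\begin{corollary}\label{cor quot}
A finite-dimensional algebra $B$ is a quotient of a finite-dimensional algebra $\Gamma$ of finite global dimension if and only if it is trace-free. In that case one can arrange that $B=\Gamma/\Gamma e\Gamma$.
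\end{corollary}
\begin{proof}
Necessity is Lenzing's theorem \cite{Le}. For sufficiency we may assume that $B$ is basic. Present $B$ by a quiver with finitely many relations. Let $R$ be the dg path algebra with an additional arrow of degree $-1$ for each relation. Then $R$ is smooth and $H^0R=B$, so Theorem \ref{main} applies.
\end{proof}

\begin{corollary}\label{cor cluster}
The cluster category of a Jacobi-finite quiver with potential $(Q,W)$ is the singularity category of a finite-dimensional algebra $\Lambda$ if and only if $W$ is rigid. If $(Q,W)$ is associated with a $\tau_2$-finite algebra $A$ of global dimension at most two, then $\Lambda$ can be chosen to be Gorenstein.
\end{corollary}
\begin{proof}
The cluster category is $\calc(R)$ for the complete Ginzburg algebra $R$. This algebra is connective, its simple modules are perfect, and $H^0R$ is the Jacobian algebra \cite{Am,KeY}. By definition \cite{DWZ}, $W$ is rigid exactly when the Jacobian algebra is trace-free. In the second case, $R$ is quasi-isomorphic to the derived tensor algebra of $\RHom_A(DA,A)[2]$, see \cite{Ke3}.
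\end{proof}

\subsection{Quotient singularities and surfaces}

\begin{corollary}\label{cor G}
Let $G\subset GL_d(k)$, $d\ge2$, be a finite group that acts freely outside the origin, and let $S=k[[x_1,\ldots,x_d]]$. Then $\Dsg(S^G)$ is the singularity category of a finite-dimensional algebra.
\end{corollary}
\begin{proof}
Apply Proposition \ref{KY} to the skew group algebra $E=S\rtimes G$ and the averaging idempotent $e$, for which $eEe=S^G$. We must show that $B=E/EeE$ is trace-free.

The radical of $B$ is spanned by the images of the elements $sg$, where $s$ is a polynomial without constant term and $g\in G$. If $g\ne1$, then $s$ lies in the ideal generated by the elements $x-g(x)$ with $x$ linear, so $sg$ is a sum of commutators. If $g=1$, then modulo commutators we may assume that $s$ is invariant. By the first case, $s\equiv|G|\,se$, and this is zero in $B$.
\end{proof}

\begin{corollary}\label{cor surf}
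Let $\calo$ be a complete normal surface singularity over $\mathbb C$. Then $\Dsg(\calo)$ is the singularity category of a finite-dimensional algebra if and only if $\calo$ is rational.
\end{corollary}
\begin{proof}
For a finite-dimensional algebra $\Lambda$, the group $K_0(\Dsg(\Lambda))$ is finitely generated. The group $K_0(\Dsg(\calo))$ surjects onto the class group of $\calo$, which is uncountable if $\calo$ is not rational \cite{Li}. This proves necessity.

Suppose $\calo$ is rational. Choose an affine surface $X$ whose only singularity has completion $\calo$. Let $Y\to X$ be the minimal resolution, with $n$ exceptional curves. By \cite{VdB}, $Y$ has a tilting bundle $\calo_Y\oplus\mathcal M$. After completion, its indecomposable summands are $\calo_Y$ and one bundle for each exceptional curve. Let $E$ be its endomorphism algebra and $e$ the projection onto $\calo_Y$. Then $B=E/EeE$ is finite-dimensional with $n$ simple modules, and Proposition \ref{KY} applies to the completion of $E$. It remains to show that $\dim B/[B,B]\le n$.

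The Hochschild--Kostant--Rosenberg theorem gives
\[E/[E,E]=HH_0(Y)=H^0(\calo_Y)\oplus H^1(\Omega^1_Y),\]
and $eEe$ maps onto the first summand. So $B/[B,B]\cong H^1(\Omega_Y^1)$. This group can be computed on the preimage $Y'$ of a small contractible Stein neighbourhood of the singular point. There we have $H^1(\calo_{Y'})=0$ by rationality and $H^1(\Omega^2_{Y'})=0$ by Grauert--Riemenschneider vanishing. The Hodge--de Rham spectral sequence then shows that $H^1(\Omega^1_{Y'})$ is a subquotient of $H^2(Y',\mathbb C)=\mathbb C^n$.
\end{proof}

\subsection{Hypersurfaces}
Let $\calo=k[[x_0,\ldots,x_d]]/(f)$ be an isolated singularity. Then $\Dsg(\calo)$ is the category $\MF(f)$ of matrix factorizations. We use the following facts.
\begin{itemize}
\item[(M1)] $\MF(f)\simeq\MF(f+uv)$ for new variables $u,v$, see \cite{Kn}.
\item[(M2)] $\MF(f)$ is idempotent complete and is generated by the residue field. The dg endomorphism algebra of this generator commutes with extension of the ground field. Its $\mathbb Z/2$-graded cohomology is the Clifford algebra of the Hessian of $f$, see \cite{Dy}.
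\item[(M3)] Let $i=0$ if $d$ is odd, and $i=1$ if $d$ is even. There is a linear form $\tau$ on $HH_{-i}(\MF(f))$ such that $\tau(\tr(\psi\phi))$ is a perfect pairing between $\End X$ and $\Hom(X,X[i])$ for every $X$. This is the Kapustin--Li pairing \cite{DM,PV}.
\end{itemize}

\begin{prop}\label{necessary}
Suppose that $\MF(f)$ is a direct factor of $\Dsg(\Lambda)$ for a finite-dimensional algebra $\Lambda$. If $d$ is odd, then $f$ is of type $A_1$. If $d$ is even, then $f$ is of type ADE.
\end{prop}
\begin{proof}
Let $d$ be odd. By Proposition \ref{obstruction}(a), the radical of $\End X$ is orthogonal to all of $\End X$. By (M3), $\End X$ is therefore semisimple for every $X$. If the Hessian were degenerate, a nonzero vector in its kernel would generate a nilpotent ideal of the Clifford algebra. This ideal has nonzero even part, because there are at least two variables. So the Hessian is nondegenerate by (M2).

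Let $d$ be even. Let $K$ be the algebraic closure of $k(\lambda)$ and let $\partial=d/d\lambda$, whose field of constants is $k$. By (M2), the category of matrix factorizations of $f$ over $K$ is a direct factor of $\Dsg(\Lambda\otimes K)$. Proposition \ref{obstruction}(b) and (M3) show that $\kappa_X=0$ for each of its objects $X$.

Let $I\subset K[[x_0,\ldots,x_d]]$ be an ideal with $f\in I^2$. Write $f=\sum a_ib_i$, where the $a_i$ generate $I$ and $b_i\in I$. The entries of the differential $\delta$ of the associated Koszul factorization generate $I$. Since its Kodaira--Spencer class vanishes, we have $\partial\delta=\delta h-h\delta$ for some $h$. Hence $\partial I\subset I$.

Suppose that $f$ is not of type ADE. We obtain a contradiction by using the ideals of \cite{BGS}. After a change of coordinates, $f=g(y_1,\ldots,y_r)+\sum z_j^2$ with $g\in\mathfrak m^3$, where $\mathfrak m=(y_1,\ldots,y_r)$. By the classification of simple singularities, one of the following two cases occurs.

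(i) We have $r\ge3$, or $r=2$ and $g\in\mathfrak m^4$. Then the zero set of the cubic part of $g$ in $\mathbb P^{r-1}$ has positive dimension. So it has a $K$-point $q$ that is not defined over $k$. Let $I$ be generated by $\mathfrak m^2$, the $z_j$, and the linear forms in $y_1,\ldots,y_r$ that vanish at $q$.

(ii) We have $r=2$ and, in suitable coordinates, $g\in(y_1,y_2^2)^3$. Let $I$ be generated by $y_1+\lambda y_2^2$, $y_2^3$ and the $z_j$.

In both cases $f\in I^2$, but $\partial I\not\subset I$.
\end{proof}

\begin{thm}\label{hyp}
The following are equivalent for an isolated hypersurface singularity $\calo$ of dimension $d$.
\begin{itemize}
\item[(a)] $\Dsg(\calo)$ is the singularity category of a finite-dimensional algebra.
\item[(b)] $\Dsg(\calo)$ is the stable category of Cohen-Macaulay modules over a finite-dimensional Gorenstein algebra.
\item[(c)] Either $d$ is even and $\calo$ is of type ADE, or $d$ is odd and $\calo$ is of type $A_1$.
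\end{itemize}
\end{thm}
\begin{proof}
Clearly (b) implies (a), and (a) implies (c) by Proposition \ref{necessary}. Assume (c). If $d=0$, then $\calo$ is itself finite-dimensional and Gorenstein. Otherwise, by (M1), we may assume that $d$ is $1$ or $2$.

For $d=1$ we have $f=x_0x_1$. The module $\calo/(x_0)$ generates $\MF(f)$, and its dg endomorphism algebra is $k[u^{\pm1}]$ with $u$ of degree $-2$. Thus $\MF(f)\simeq\calc(k[u])$, and Theorem \ref{main} applies with $A=k$ and $\Theta=k[2]$.

For $d=2$ we have $\calo=k[[x,y]]^G$ with $G\subset SL_2(k)$. The derived quotient of the skew group algebra is Morita equivalent to the derived preprojective algebra $R$ of the corresponding Dynkin quiver $Q$, see \cite{AIR,KY}. This is the derived tensor algebra of $\RHom_A(DA,A)[1]$ over $A=kQ$. The algebra $H^0R$ is trace-free by the proof of Corollary \ref{cor G}, so Theorem \ref{main} applies again.
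\end{proof}

\begin{corollary}\label{cor tilt}
Let $X$ be a projective variety with isolated singularities such that $\Dsg(X)\simeq\Dsg(\Lambda)$ for a finite-dimensional algebra $\Lambda$. This holds, for example, if the category of perfect complexes on $X$ has a tilting object. Then every hypersurface singularity of $X$ is a node if $\dim X$ is odd, and is of type ADE if $\dim X$ is even.
\end{corollary}
\begin{proof}
The category $\Dsg(X)$ is idempotent complete, because $\Dsg(\Lambda)$ is. By \cite{Or1}, it is the product of the idempotent completions of the singularity categories of the complete local rings of $X$. Now apply Proposition \ref{necessary}.
\end{proof}

\section{Examples}\label{sect 9}

\begin{example}\label{ex qh}
Every nonzero quotient $B$ of a quasi-hereditary algebra has a primitive idempotent $e$ with $eBe=k$. To find it, take the first idempotent of a heredity chain that survives in $B$. The four corners of the preprojective algebra of type $D_4$ have dimensions $2,2,2,4$. So for the Kleinian singularity $D_4$, no algebra $\Gamma$ as in Theorem \ref{main}(b) is quasi-hereditary.
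\end{example}

\begin{example}
Consider the quiver $1\rightleftarrows0\rightleftarrows2$, and let $y,z$ be its two cycles of length two at the vertex $0$. For $q\in k^\times$, let $B_q$ be defined by the relation $yz=q\,zy$ and by the vanishing of the cycles of length two at the vertices $1$ and $2$. Modulo commutators, the radical of $B_q$ is spanned by $yz$, subject to the single relation $(1-q)\,yz=0$.

By Corollary \ref{cor quot}, $B_q$ is a quotient of an algebra of finite global dimension if and only if $q\ne1$. All these algebras have the same quiver, which has no loops, and the same Cartan matrix.
\end{example}

\begin{example}
Let $Q$ be an acyclic quiver, $A=kQ$ and $\Theta=\RHom_A(DA,A)[m+1]$ with $m\ge1$. Then $\calc(R)$ is the $m$-cluster category of $Q$, and $H^0R=kQ$ is trace-free. So Theorem \ref{main} produces a Gorenstein realization. For $m=2$ and $Q$ of type $\mathbb A$, the dimer tree algebras of \cite{SS} are explicit realizations of this kind.

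In contrast, the oriented triangle with double arrows has no rigid potential \cite{DWZ}. By Corollary \ref{cor cluster}, none of its Jacobi-finite potentials has a cluster category that is the singularity category of a finite-dimensional algebra.
\end{example}

\end{document}
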